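\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amsthm,amssymb}
\usepackage[margin=28mm]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem*{claim}{Claim}
\DeclareMathOperator{\Aut}{Aut}
\newcommand{\RR}{\mathcal R}
\newcommand{\PP}{\mathbb P}

\begin{document}
\title{\bf Asymptotic Minors, Planarity,\\ and Quasi-Transitive Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Asymptotic minors are the large-scale counterpart of graph minors. Georgakopoulos and Papasoglu conjectured that a connected, locally finite, quasi-transitive graph excludes some finite asymptotic minor if and only if it is quasi-isometric to a planar graph. We prove this conjecture in full. In particular, we show that every inaccessible quasi-transitive graph contains all finite graphs as asymptotic minors, whether or not its automorphism group is discrete.
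\end{abstract}

\section{Introduction}

A graph is \emph{quasi-transitive} if its automorphism group has finitely many orbits on vertices. All quasi-transitive graphs in this paper are connected and locally finite; other definitions are in Section~\ref{sec:prelim}. For such graphs, excluding a minor comes close to planarity. Thomassen~\cite{Th} proved that a one-ended vertex-transitive graph excluding a finite minor is planar. Esperet, Giocanti and Legrand-Duchesne~\cite{EGL} described all minor-excluded quasi-transitive graphs, and Esperet and Giocanti~\cite{EG} deduced that they are quasi-isometric to planar graphs.

This conclusion is invariant under quasi-isometry, but the hypothesis is not. Say that a graph is \emph{asymptotically minor-excluded} if some finite graph is not an asymptotic minor of it. Georgakopoulos and Papasoglu proposed the following.

\begin{conj}[{\cite[Conjecture 9.3]{GP}; see also \cite{M24}}]\label{conj}
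A quasi-transitive graph is asymptotically minor-excluded if and only if it is quasi-isometric to a planar graph.
\end{conj}

MacManus~\cite{M24} proved Conjecture~\ref{conj} for Cayley graphs of finitely presented groups. He recently showed that a quasi-transitive graph is quasi-isometric to a planar graph whenever it is quasi-isometric to a graph excluding a finite or countable clique minor~\cite{M26}. This does not settle the conjecture, since in general a graph that excludes a fat minor need not be quasi-isometric to a minor-excluded graph~\cite{AD}. Albrechtsen and Hamann~\cite{AH} found asymptotic half-grid minors in all accessible quasi-transitive graphs that are not quasi-isometric to trees. Our main result confirms the conjecture.

\begin{thm}\label{main}
For a quasi-transitive graph $X$, the following are equivalent:
\begin{enumerate}
\item[(1)] $X$ is asymptotically minor-excluded;
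\item[(2)] $K_5$ is not an asymptotic minor of $X$;
\item[(3)] $X$ is quasi-isometric to a planar graph.
\end{enumerate}
\end{thm}

Theorem~\ref{main} follows from the next two results.

\begin{thm}\label{oneended}
Every one-ended, asymptotically minor-excluded, quasi-transitive graph is quasi-isometric to a planar graph.
\end{thm}

\begin{thm}\label{inacc}
Every inaccessible quasi-transitive graph contains every finite graph as an asymptotic minor.
\end{thm}

Theorem~\ref{inacc} contains the accessibility theorems for minor-excluded graphs~\cite{EGL} and for graphs quasi-isometric to planar graphs~\cite{M23}. Quasi-transitive graphs need not be quasi-isometric to Cayley graphs~\cite{EFW}, and most of our work concerns inaccessible graphs for which no discrete group is available.

Our starting point is an argument of Campbell et al.~\cite{C}, who showed that a large grid minor yields a large induced grid minor or a large complete minor. They cut the grid into cells. A cell without a jump is essentially flat, while a jump in every cell lets the strands of the grid cross repeatedly and form a complete minor. We apply this dichotomy to a grid whose strands are far-apart rays. A jump or cross that occurs arbitrarily far out can be reused as often as we wish, and the resulting complete minor is fat. So it remains to exploit flatness. In the one-ended case, flatness arranges random walk trajectories in a circle, on which the automorphism group acts as a convergence group. In the inaccessible case, a non-discrete automorphism group produces a cross of bounded size, which we translate into the flat part of the grid.

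We borrow several other ideas. Ray graphs and the pebble game on them are due to Bowler et al.~\cite{B}, and translating one crossing to obtain many goes back to Thomassen~\cite{Th}. The overlapping detours in Section~\ref{sec:cables} come from proofs of the coarse Menger theorem for two paths~\cite{AHJKW,GP,NSS}. Lemma~\ref{match} adapts Pym's linkage argument~\cite{P}, and translated shortest paths are used in Section~\ref{sec:lf} much as in~\cite{M24}.

The paper is arranged as follows. Section~\ref{sec:rays} sets up the dichotomy, and Section~\ref{sec:one} proves Theorem~\ref{oneended}. Section~\ref{sec:lf} treats discrete groups acting on inaccessible graphs. Sections~\ref{sec:cables} and~\ref{sec:switch} construct the crosses needed in the non-discrete case. Section~\ref{sec:end} proves Theorems~\ref{inacc} and~\ref{main}.

\section{Preliminaries}\label{sec:prelim}

Throughout, $X$ is an infinite quasi-transitive graph with metric $d$, and $K$ is a positive integer. All constants may depend on $X$. Let $B_r(x)$ and $N_r(A)$ be the sets of vertices within distance $r$ of a vertex $x$ and a set $A$. Two sets or walks are \emph{$K$-far} if their distance exceeds $K$. A \emph{ray} is a one-way infinite walk that visits each vertex finitely often. Every ray converges to an end. A function \emph{drops by at most $C$} along a walk if no value is more than $C$ below an earlier value.

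By quasi-transitivity there is a function $D(r)>r$ with the following property. Any two vertices at distance $r+1$ from $x$ that lie in the same component of $X-B_r(x)$ are joined by a path in $B_{D(r)}(x)\setminus B_r(x)$.

\subsection{Fat minors}

A \emph{$K$-fat model} of a finite graph $H$ consists of a connected set for each vertex of $H$ and, for each edge, a path joining the two corresponding sets. Any two of these objects must be $K$-far, unless they represent an edge and one of its ends. If $X$ has such a model for every $K$, then $H$ is an \emph{asymptotic minor} of $X$. The set of asymptotic minors is closed under minors and invariant under quasi-isometry~\cite{GP}.

Given $K$ and a family of sets, a \emph{rung} is a walk between two members that is $K$-far from all other members.

\begin{lem}\label{rung}
Split a family of pairwise $2K$-far sets into two classes. If a walk $\pi$ joins the two classes, then so does some rung in $N_K(\pi)$.
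\end{lem}

\begin{proof}
Take the subwalk from the last vertex within distance $K$ of the first class to the next vertex within distance $K$ of the second. Extend it at both ends by shortest paths.
\end{proof}

\subsection{Ends and pieces}

The graph $X$ is \emph{accessible} if, for some $k$, any two ends are separated by at most $k$ vertices. This property is invariant under quasi-isometry, and for Cayley graphs it agrees with accessibility of the group~\cite{TW}.

A \emph{piece} is an infinite connected subgraph $Y$ whose stabiliser $\Gamma_Y\le\Aut(X)$ has finitely many orbits on $V(Y)$, and whose distinct ends lie in distinct ends of $X$. We regard the ends of $Y$ as ends of $X$. Distances in $Y$ are bounded in terms of distances in $X$, so asymptotic minors of $Y$ are asymptotic minors of $X$. A piece is \emph{$R$-deep} if no ball of radius at most $R$ in $X$ separates two of its ends.

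We use the following standard consequence of the theory of structure trees \cite{DD,TW,HLMR,H}.

\begin{lem}\label{pieces}
If $X$ is inaccessible, then for every $R$ it has an inaccessible $R$-deep piece. If $X$ is accessible and all its one-ended pieces are quasi-isometric to planar graphs, then so is $X$.
\end{lem}

Indeed, for each $k$ there is an $\Aut(X)$-invariant tree-decomposition of finite adhesion, with finitely many orbits of edges, whose infinite parts are pieces, and which distinguishes all ends separated by at most $k$ vertices. If all parts are accessible, then so is $X$. Moreover, $X$ is quasi-isometric to the disjoint union of the parts with one bridge added for each edge of the tree.

\begin{lem}\label{quotient}
Let $Y$ be a piece. Let $\Lambda$ be a normal subgroup of $\Gamma_Y$ that has finite orbits and contains the pointwise stabiliser in $\Gamma_Y$ of a finite set. Then $\Gamma_Y/\Lambda$ is finitely generated and quasi-isometric to $Y$.
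\end{lem}

\begin{proof}
By normality, the orbits of $\Lambda$ in $Y$ have bounded diameter, so $Y$ is quasi-isometric to its quotient by $\Lambda$. The group $\Gamma_Y/\Lambda$ acts on this quotient with finite stabilisers and finitely many orbits. Apply the \v{S}varc--Milnor lemma.
\end{proof}

\section{Ray graphs and crosses}\label{sec:rays}

Let $\RR$ be a finite family of rays that converge to the same end and have pairwise $2K$-far tails. The \emph{ray graph} $G_K(\RR)$ has vertex set $\RR$. Two rays are adjacent if no finite set meets all rungs between them.

\begin{lem}\label{trace}
There is a finite set $Z$ such that every walk avoiding $Z$ visits the sets $N_K(\alpha)$, for $\alpha\in\RR$, in the order of a walk in $G_K(\RR)$, possibly with pauses. In particular, $G_K(\RR)$ is connected.
\end{lem}

\begin{proof}
Choose a finite set $Z'$ that meets all rungs between non-adjacent rays and contains every vertex within distance $K$ of two rays. Let $Z=N_K(Z')$. As in Lemma~\ref{rung}, consecutive visits to two different sets give a rung avoiding $Z'$.
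\end{proof}

We build models from pairwise $K$-far connected sets called \emph{pebbles}. Each pebble consists of a finite part and a tail of its own ray in $\RR$. A pebble on $\alpha$ can \emph{slide} to an adjacent unoccupied ray $\beta$. To do this, choose a rung so far out that it and the tail of $\beta$ that it reaches are $K$-far from all finite parts built so far. Then replace the tail of $\alpha$ beyond the rung by the rung and that tail of $\beta$.

Pebbles on adjacent rays can likewise be joined by a far-out rung, which we record as a finite part and keep as an edge path. The two tails up to this rung are added to the finite parts of their pebbles. Thus, if $t$ pebbles can be moved so that each pair is adjacent at some time, then $X$ has a $K$-fat model of $K_t$.

Given a path $\alpha_{-t-5},\dots,\alpha_{t+5}$ in $G_K(\RR)$, a \emph{cross} is a $K$-far pair of double rays with the following two properties. Both are $K$-far from $\RR\setminus\{\alpha_{-4},\dots,\alpha_4\}$. For some $-4\le a<b<c<d\le4$, one ends in tails of $\alpha_a$ and $\alpha_c$, and the other ends in tails of $\alpha_b$ and $\alpha_d$.

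The next lemma is our version of the crossing argument in~\cite{C}.

\begin{lem}\label{crossing}
Let $t\ge3$, and suppose that $X$ has no $K$-fat model of $K_t$. Then:
\begin{enumerate}
\item[(i)] no subtree of $G_K(\RR)$ has $t$ leaves;
\item[(ii)] the middle vertex of a path on $2t+1$ vertices in $G_K(\RR)$ has no neighbour off the path;
\item[(iii)] for every path $\alpha_{-t-5},\dots,\alpha_{t+5}$, some finite set meets every cross.
\end{enumerate}
\end{lem}

\begin{proof}
If (i) fails, place $t$ pebbles on the leaves. Each can slide next to any other and return.

If (ii) or (iii) fails, place $t$ pebbles on the path. It suffices to exchange any two consecutive pebbles. Slide the first and all those before it to one end of the path, and slide the rest to the other end. In case (ii), park the first pebble on the extra neighbour while the second passes.

In case (iii), choose a cross that is $K$-far from all finite parts built so far, and treat its four tails as occupied. Slide the two pebbles to $\alpha_{a-1}$ and $\alpha_{d+1}$. Join them by far-out rungs to $\alpha_a$ and $\alpha_d$, and extend them along the two double rays. They now occupy $\alpha_c$ and $\alpha_b$ respectively.
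\end{proof}

Applying (i) to a breadth-first search tree, and (ii) to its root-to-leaf paths, gives the following.

\begin{cor}\label{flat}
Under the same assumption, $G_K(\RR)$ has maximum degree less than $t$. Its vertices are covered by fewer than $t$ paths, on each of which all but the first $t$ and last $t$ vertices have degree $2$ in $G_K(\RR)$.
\end{cor}

\section{One-ended graphs}\label{sec:one}

This section proves Theorem~\ref{oneended}. Let $X$ be one-ended, and suppose that $K_t$ is not an asymptotic minor of $X$, where $t\ge3$. Let $\Gamma=\Aut(X)$, and fix a vertex $o$.

If $|B_n(o)|\le n^5$ for infinitely many $n$, then $X$ is quasi-isometric to a finitely generated nilpotent group \cite[Theorem 5.11]{W}. Such groups are finitely presented, so we are done by~\cite{M24}. Otherwise, the transition probabilities of simple random walk satisfy $\sup_{x,y}p_n(x,y)=O(n^{-5/2})$ \cite[Section 14]{W}. Assume this from now on.

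Let $\Delta$ be the maximum degree. Let $\PP$ be the law of simple random walk started at $x$ with probability proportional to $(2\Delta)^{-d(o,x)}$. Its null sets are $\Gamma$-invariant, and the stabiliser $\Gamma_o$ preserves $\PP$. The walk is transient, so it is almost surely a ray. For independent walks $\alpha,\beta$ and $g\in\Gamma$, the probability that $d(\alpha_i,g\beta_j)\le K$ is
\[
O_K\big((1+\max\{i,j\})^{-5/2}\big).
\]
This is summable over $(i,j)$. Hence $\alpha$ and $\beta$ almost surely \emph{diverge}, meaning that they have $K$-far tails for every $K$. Each of these probabilities tends to $0$ as $d(o,go)\to\infty$. By dominated convergence,
\begin{equation}\label{apart}
d(\alpha,g\beta)\to\infty\quad\text{in probability as }d(o,go)\to\infty.
\end{equation}

For a finite family $\RR$ of pairwise diverging rays, the graphs $G_K(\RR)$ decrease with $K$. Let $G(\RR)$ be their eventual value. If $\RR'\subseteq\RR$, then
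\begin{equation}\label{torso}
\begin{gathered}
\alpha\beta\in E(G(\RR'))\text{ if and only if }G(\RR)\text{ has an}\\
(\alpha,\beta)\text{-path with no internal vertex in }\RR'.
\end{gathered}
\end{equation}
The forward implication follows from Lemma~\ref{trace}. For the converse, concatenate far-out rungs and segments of the intermediate rays.

\begin{lem}\label{cycle}
For a finite family $\RR$ of independent walks, $G(\RR)$ is almost surely a path or a cycle.
\end{lem}

\begin{proof}
Call four rays \emph{bad} if their ray graph has a vertex of degree $3$. By \eqref{torso}, it suffices to show that this has probability zero. If not, then there are families $\RR$ containing arbitrarily many disjoint bad quadruples. By Corollary~\ref{flat}, boundedly many vertices of $G(\RR)$ lie within distance $t$ of a vertex of degree at least $3$. So some bad quadruple avoids these vertices. By \eqref{torso}, three of its members are the leaves of a subdivided claw in $G(\RR)$. The legs of this claw have length greater than $t$, contradicting Lemma~\ref{crossing}(ii).
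\end{proof}

Close up $G(\RR)$ to a cycle if it is a path. This gives a circular order on $\RR$, defined up to reversal. By \eqref{torso}, these orders are compatible with taking subfamilies. Let $\lambda$ be Lebesgue measure on $S^1=\mathbb R/\mathbb Z$.

\begin{lem}\label{circle}
There is a measurable map $\xi$ from walks to $S^1$, with law $\lambda$, that almost surely respects these orders. There is also a homomorphism $\rho\colon\Gamma\to\operatorname{Homeo}(S^1)$ such that, for each $g$, almost surely $\xi(g\alpha)=\rho(g)\xi(\alpha)$.
\end{lem}

\begin{proof}
By Fubini's theorem, we can fix three rays such that Lemma~\ref{cycle} remains true when they are added to $\RR$. Use them to orient the circular orders, and cut at the first of them. This defines a measurable relation $\prec$ that almost surely orders any finite sample linearly. Let $\xi(\alpha)=\PP\{\beta:\beta\prec\alpha\}$. The $n$th moment of $\xi$ is the probability that a specified one of $n+1$ samples is the largest, which is $1/(n+1)$. So $\xi$ is uniform. Almost surely $\alpha\prec\beta$ implies $\xi(\alpha)\le\xi(\beta)$, and equality has probability zero.

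Now let $g\in\Gamma$. For almost every sequence $(\alpha^i)$ of walks, both $(\xi(\alpha^i))$ and $(\xi(g\alpha^i))$ are dense sequences of distinct points. They have the same circular order up to reversal, since $g$ preserves ray graphs. Thus a homeomorphism $\rho(g)$ takes the first to the second. Adding one more walk to the sequence shows that $\xi\circ g=\rho(g)\circ\xi$ almost surely. This identity determines $\rho(g)$, so $\rho$ is a homomorphism.
\end{proof}

\begin{lem}\label{dirac}
If $d(o,g_no)\to\infty$, then every weak limit of the measures $\rho(g_n)_*\lambda$ is a point mass.
\end{lem}

\begin{proof}
Suppose that the measures converge, and that the limit has distinct points $p,q$ in its support. By \eqref{apart}, we may pass to a subsequence such that, for almost every fixed $\alpha$, we have $d(\alpha,g_n\beta)\to\infty$ in probability. Choose six rays whose $\xi$-values are arranged with $p$ and $q$ in the circular order
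\[
a,\ b_1,\ p,\ b_2,\ c,\ e_1,\ q,\ e_2.
\]
By Fubini's theorem, we may assume that all the almost sure statements above hold for these rays together with a further random walk. No $b_ie_j$ is an edge of $G(\{a,b_i,c,e_j\})$. Every finite set lies in $N_K(a)$ for large $K$. Hence some $N_K(a\cup c)$ meets every walk from $b_1\cup b_2$ to $e_1\cup e_2$.

Take independent walks $\beta,\beta'$ and a shortest path $\sigma$ between their first vertices. With probability tending to $1$, the connected set $g_n(\beta\cup\sigma\cup\beta')$ avoids $N_K(a\cup c)$. With probability bounded away from $0$, the point $\xi(g_n\beta)$ lies in the arc between $\xi(b_1)$ and $\xi(b_2)$ containing $p$, and $\xi(g_n\beta')$ lies in the corresponding arc containing $q$. Suppose both events occur. In the ray graph of $g_n\beta$ and the six fixed rays, $g_n\beta$ is adjacent to $b_1$ or $b_2$. So it is joined to one of them outside $N_K(a\cup c)$. Similarly, $g_n\beta'$ is joined to $e_1$ or $e_2$ outside $N_K(a\cup c)$. This is a contradiction.
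\end{proof}

\begin{proof}[Proof of Theorem~\ref{oneended}]
By Lemma~\ref{dirac}, $\ker\rho$ has finite orbits. The group $\rho(\Gamma_o)$ preserves $\lambda$, so it lies in $O(2)$. Approximate $\xi$ in probability by a function that depends on finitely many steps and is constant on walks starting outside some ball. This function is invariant under the pointwise stabiliser of a larger ball. Hence, for large $r$, the pointwise stabiliser of $B_r(o)$ maps into any prescribed neighbourhood of the identity in $O(2)$. A small neighbourhood contains no non-trivial subgroup, so this stabiliser lies in $\ker\rho$. Thus $\rho(\Gamma_o)$ is finite. By Lemma~\ref{quotient}, $\rho(\Gamma)$ is finitely generated and quasi-isometric to $X$.

Let $f_n=\rho(g_n)$ be distinct, so that $d(o,g_no)\to\infty$. By Lemma~\ref{dirac}, along a subsequence $(f_n)_*\lambda\to\delta_p$ and $(f_n^{-1})_*\lambda\to\delta_q$ for some $p,q$. Let $I$ be a closed arc of positive length avoiding $p$. The arc $f_n^{-1}(I)$ has length tending to $0$, while its $(f_n^{-1})_*\lambda$-measure is $\lambda(I)$. So these arcs shrink to $q$. Hence $f_n\to p$ locally uniformly on $S^1\setminus\{q\}$.

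This says that $\rho(\Gamma)$ is a discrete convergence group on $S^1$. By the theorem of Tukia~\cite{Tu}, Gabai~\cite{Ga}, and Casson and Jungreis~\cite{CJ}, its orientation-preserving subgroup is isomorphic to a Fuchsian group. A finitely generated Fuchsian group is quasi-isometric to a tree or to the hyperbolic plane, and hence to a planar graph.
\end{proof}

\section{Rigid pieces}\label{sec:lf}

A piece $Y$ is \emph{rigid} if the pointwise stabiliser in $\Gamma_Y$ of some finite set fixes every end of $Y$. We deal with inaccessible rigid pieces using the following lemma.

\begin{lem}\label{torsion}
Let $X$ be a Cayley graph of a finitely generated group with an infinite abelian torsion subgroup $L$. Then $X$ has a $K$-fat model of $K_{t,t}$ for all $K$ and $t$.
\end{lem}

\begin{proof}
The group acts on the left. Let $M(r)$ be the largest order of a finite subgroup generated by a subset of $B_r(1)$. By conjugation, elements of $L$ that move a given vertex by at most $r$ generate a group of order at most $M(r)$.

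Let $r_i=10^iK$. Choose finite subgroups $1=F_0<\dots<F_t<L$ with $|F_i|>|F_{i-1}|M(6r_i)$. Let $\Theta\ni1$ be a finite connected $F_t$-invariant set, of diameter $c$. Let $r=2r_t$, and choose a finite subgroup $E$ with $F_t<E<L$ and $|E|>|F_t||B_{2(r+c)}(1)|$. Call $d(x,E)$ the \emph{height} of $x$; it is $E$-invariant.

Take shortest paths from $E$ to elements $f_n\in L$ whose heights tend to infinity. After translating by elements of $E$ and passing to a subsequence, they start at $1$ and converge to a ray $\gamma$. The vertex $\gamma_s$ has height $s$. Let $d_i(x)=d(x,F_i\gamma)$, and let
\[
U_i=\{x: d_i(x)\le r_i\text{ and }d_{i-1}(x)-d_i(x)>r_i\}.
\]

\begin{claim}
For $1\le i\le t$ and every $s$, some walk in $U_i$ meets each of $F_i\gamma_0,\dots,F_i\gamma_s$.
\end{claim}

Let $H_s$ and $H_s^+$ be generated by the elements of $F_i$ that move $\gamma_s$ by at most $2r_i$ and $6r_i$ respectively. Comparing heights gives $d(f\gamma_s,F_{i-1}\gamma_s)\le2d_{i-1}(f\gamma_s)$ for $f\in F_i$. So $f\gamma_s\in U_i$ if $f\notin F_{i-1}H_s$, and $N_{r_i}(f\gamma_s)\subseteq U_i$ if $f\notin F_{i-1}H_s^+$. In the latter case, the points of $fH_s\gamma_s$ are joined to each other in $U_i$.

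We construct proper subgroups $A_s<F_i$ containing $F_{i-1}$ such that, for every $f\in F_i\setminus A_s$, a walk as claimed ends at $f\gamma_s$. Let $A_0=F_{i-1}H_0^+$. If $H_{s+1}\le A_s$, then let $A_{s+1}=A_s$ and extend each walk by one edge. Otherwise let $A_{s+1}=F_{i-1}H_{s+1}^+$. For $f\in F_i\setminus A_{s+1}$, the coset $fH_{s+1}$ contains some $f'\notin A_s$. Extend the walk ending at $f'\gamma_s$ to $f'\gamma_{s+1}$, and then to $f\gamma_{s+1}$. This proves the claim.

Next we find hubs. At most $|F_t||B_{2(r+c)}(1)|$ vertices of any given height satisfy $d_t\le r+c$. So some $g\in Ef_n$ has $d_t(g)>r+c$. Since $L$ is abelian, $g\Theta$ is $F_t$-invariant and $d(g,f_n)$ is at most the diameter of $E$. Walk from $g$ to $f_n$, and then back along the chosen shortest path until it merges with $\gamma$. Let $\pi$ be the part of this walk up to the first vertex with $d_t=r$. Then $g\Theta\cup F_t\pi$ is finite, connected, $F_t$-invariant, and at distance exactly $r$ from $F_t\gamma$. Its minimum height tends to infinity with $n$.

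Choose $t$ such sets $T_1,\dots,T_t$ that are pairwise $10r$-far. Let $\sigma_j$ be a path of length $r$ from some $\gamma_{s_j}$ to $T_j$. By the claim, there is a walk $P_i$ in $U_i$ that contains a vertex $f_{ij}\gamma_{s_j}$, with $f_{ij}\in F_i$, for every $j$. The \emph{spoke} $f_{ij}\sigma_j$ joins $P_i$ to $T_j$. For $l\ge i$, its vertex at distance $k$ from its start has $d_l=k$.

If $l>i$, then $d_{l-1}-d_l$ vanishes on this spoke, so the spoke is $(r_l/2)$-far from $P_l$. If $l<i$, then $d_{i-1}\ge\max\{k,r_i-k\}\ge r_i/2$ on the spoke, while $d_{i-1}\le r_i/10$ on $P_l$. So the spoke is $K$-far from every $P_l$ with $l\ne i$. Comparing $d_{i-1}$ also shows that the walks $P_i$ are pairwise $10K$-far.

Follow each spoke from $T_j$ to its first vertex at distance $K+1$ from $P_i$, and add this part to $T_j$. Use a shortest path from that vertex to $P_i$ as an edge path. This gives the required model.
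\end{proof}

\begin{cor}\label{rigid}
An inaccessible rigid piece contains every finite graph as an asymptotic minor.
\end{cor}

\begin{proof}
Let $\Lambda$ be the kernel of the action of $\Gamma_Y$ on the ends of the piece $Y$. Choose a finite connected set $S$ that pairwise separates three ends in $Y$. For $g\in\Lambda$, the set $gS$ separates the same ends, so it meets $S$. Thus $\Lambda$ has finite orbits. By Lemma~\ref{quotient}, $Y$ is quasi-isometric to a finitely generated inaccessible group. Dunwoody~\cite{D} proved that such a group has an infinite locally finite subgroup. Every infinite locally finite group has an infinite abelian subgroup~\cite{HK}. Apply Lemma~\ref{torsion}.
\end{proof}

\section{Cables}\label{sec:cables}

Let $\gamma$ be a geodesic ray, and call $h(x)=d(\gamma_0,x)$ the \emph{height} of $x$. Say that $\gamma$ is \emph{$R$-thick} if, for all $r\le R$ and $s>2r$, the ball $B_r(\gamma_s)$ does not separate $\gamma_0$ from the end of $\gamma$.

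An \emph{$(m,K,W)$-cable along $\gamma$} is a family of $m$ pairwise $K$-far rays, called \emph{wires}, with three properties. Each wire starts at height at most $W$, the height drops by at most $W$ along it, and each of its vertices $p$ satisfies $d(p,\gamma_{h(p)})\le W$.

\begin{lem}\label{cable}
For all $m$ and $K$ there are $R$ and $W$ such that there is an $(m,K,W)$-cable along every $R$-thick geodesic ray.
\end{lem}

\begin{proof}
We use induction on $m$, taking $\gamma$ itself for $m=1$. Suppose we have an $(m,100K,W)$-cable with $W\ge100K$. Let $\phi(z)$ be the distance from $z$ to its wires. Let $\ell=50(m+1)W$ and $D=D(4\ell)$, and assume that $\gamma$ is $4\ell$-thick. Here `bounded' means bounded in terms of $X$, $m$ and $K$.

For each large $N$, we find $m+1$ pairwise $K$-far walks that start at bounded height, reach height $N$, stay at bounded distance from $\gamma$, and have bounded drop in height. Shortening them to paths and taking a limit as $N\to\infty$ then proves the lemma.

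\smallskip\emph{Step 1: Detours.}
For $s>8\ell$, there is a path in $B_D(\gamma_s)\setminus B_{4\ell}(\gamma_s)$ from $\gamma_{s-4\ell-1}$ to $\gamma_{s+4\ell+1}$. Its ends have $\phi\le W$. Any vertex $z$ on it with $\phi(z)\le3W$ is within distance $7W$ of $\gamma_{h(z)}$, so $|h(z)-s|>3\ell$. Hence it has a subpath $E_s$ that starts below height $s-3\ell$, ends above height $s+3\ell$, and has $\phi\ge3W$ with equality at its ends. List these paths for $s=9\ell,9\ell+80K,\dots$, until $s\ge N$.

\smallskip\emph{Step 2: Shortcuts.}
Consider a list of walks, and a shortest path of length at most $\kappa$ from a vertex $x$ of one walk to a vertex $y$ of a later walk. A \emph{$\kappa$-shortcut} replaces these two walks, and all those between them, by a single walk. It follows the first walk to $x$, then the path, and then the second walk from $y$. Each current walk \emph{owns} the interval of original walks that it replaces.

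Original vertices have \emph{generation} $0$. New vertices have generation one more than the larger generation of $x$ and $y$. By induction,
\begin{equation}\label{gen}
\begin{gathered}
\text{a vertex of generation $g$ is within distance $g\kappa$ of}\\
\text{at least $g+1$ original walks owned by its walk.}
\end{gathered}
\end{equation}

Make $20K$-shortcuts along paths in $\{\phi\ge3W\}$ for as long as possible. A ball of radius $20gK$ meets at most $(40gK+2D)/(80K)+1$ detours. So \eqref{gen} gives $20gK\le D$ for every generation $g$ that occurs. Label the vertices of $E_s$ by $s$, and give new vertices the label of $x$. Labels are non-decreasing along the whole list, and a vertex labelled $s$ lies in $B_{2D}(\gamma_s)$.

Call a vertex of a walk a \emph{port} if it has $\phi\le3W+20K$. Since no shortcut remains, vertices of distinct walks at distance at most $20K$ are both ports.

\smallskip\emph{Step 3: Spacing.}
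Trim each walk to end at its highest port, and then to start at its lowest remaining port. Let the $i$th walk $J_i$ start at height $a_i$ and end at height $b_i$. Then $a_{i+1}\le b_i-5\ell$.

Keep $J_1$. Having kept $J_i$, next keep $J_{j+1}$, where $j$ is the last index with $b_j\le b_i+2\ell$; stop if there is no such walk. Consecutive intervals now overlap by at least $3\ell$. Apply the symmetric procedure from the other end of the list. Finally, repeatedly delete any $J_{i+1}$ with $a_{i+2}\le b_i-\ell$. The resulting list $J_1,\dots,J_n$ has $a_1\le9\ell$, $b_n\ge N$, and
\[
a_{i+1}>a_i+2\ell,\qquad b_{i+1}>b_i+2\ell,\qquad a_{i+1}\le b_i-\ell<a_{i+2}.
\]
For $1\le i<n$, define the \emph{window}
\[
I_i=[\max\{a_{i+1},b_{i-1}\},\min\{b_i,a_{i+2}\}],
\]
omitting undefined terms. The windows occur in order and have length at least $\ell$. The gap between $I_i$ and $I_{i+1}$ has ends $b_i$ and $a_{i+2}$.

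\smallskip\emph{Step 4: Feet.}
Extend each end of each $J_i$, except the start of $J_1$ and the end of $J_n$, by a shortest path to the wires. These \emph{feet} have length at most $4W$.

Suppose that a vertex $q$ of one extended walk is within distance $6K$ of a vertex $p$ of another, say the extension of $J_i$. Then $q$ is a port or lies on a foot. Indeed, otherwise $\phi(p)>3W+14K$, so $p$ is within distance $6K$ of $J_i$, and $d(q,J_i)\le12K$ contradicts Step 2. Since $a_{i+3}>b_i+\ell$, it follows that a ball of radius $3K$ meets at most three extended walks.

Regard the extended walks as a new original list, and make $K$-shortcuts along paths in $\{\phi>K\}$ for as long as possible. By \eqref{gen}, no generation exceeds $2$. Call the resulting walks \emph{jumps}. Extending the labels as before shows that jumps stay at bounded distance from $\gamma$ and have bounded drop. A jump is $K$-far from the wires except on its end feet, each of which is $K$-far from all wires but one.

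Suppose that vertices $p,q$ of distinct jumps are within distance $K$. Then $\phi(p),\phi(q)\le2K$. By \eqref{gen}, each is within distance $2K$ of a foot owned by its jump. These must be the feet at $b_i$ and $a_{i+2}$ for some $i$, and they end on the same wire. No shortcut meets $\{\phi\le2K\}$ near these feet, since by \eqref{gen} it would have given them the same owner. So $p$ and $q$ lie on these feet, which are still end feet of their jumps. Apart from such pairs of feet, distinct jumps are $K$-far.

\smallskip\emph{Step 5: Rerouting.}
Say that $I_i$ \emph{survives} if $J_i$ and $J_{i+1}$ have different owners. Between two consecutive surviving windows, exactly one jump ends and exactly one starts. In each surviving window, choose $m$ heights at distance at least $50W$ from each other and from the ends of the window. At each such height $s$, Lemma~\ref{rung} gives a rung in $B_{W+K}(\gamma_s)$ across any partition of the wires into two non-empty classes. These rungs have $\phi\le2W+K$ and are far in height from all feet. So they are $K$-far from all jumps.

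Start $m+1$ walks along the wires and the first jump. The walk on the wire where the second jump starts leaves along that jump, and its wire becomes vacant. At each chosen height, a walk may cross a rung onto the vacant wire, which moves the vacancy. The set of possible vacant wires grows at each chosen height until it contains all wires. So, by the end of each surviving window, we can vacate the wire $P$ on which the next jump to finish ends.

Let $P'$ be the wire on which the next jump to begin starts, if there is one. If $P'=P$, then the arriving walk follows $P$ between the two feet and leaves along the new jump. Otherwise it continues along $P$, and the walk on $P'$ leaves along the new jump. Repeat this for all surviving windows.

The exceptional pairs of feet from Step 4 lie on a single walk. Distinct used segments of a wire are separated in height by more than $30W$, as are rungs at distinct chosen heights. Hence the $m+1$ walks are pairwise $K$-far. Each changes between wires, rungs and jumps a bounded number of times per surviving window, and treats these windows in order. So each has bounded drop.
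\end{proof}

\section{Switches}\label{sec:switch}

Let $Y$ be an $R$-deep piece. For $r\le R$, the component of $X-B_r(z)$ containing the ends of $Y$ is the \emph{main} component. A vertex $x$ of $X$ is \emph{central} if it lies in the main component whenever $r\le R$ and $d(x,z)>2r$. A geodesic ray from a central vertex to an end of $Y$ is $R$-thick.

If $B_r(z)$ meets a geodesic on both sides of one of its vertices $x$, then $d(x,z)\le2r$. Hence all vertices on a geodesic double ray between two ends of $Y$ are central. So is $\gamma_s$, whenever $s>3R$ and $\gamma$ is a geodesic ray from a central vertex to an end of $Y$.

A \emph{$C$-arm} at $x$ is a finite walk or ray that starts in $B_C(x)$, along which the distance from $x$ drops by at most $C$. It is \emph{$r$-long} if its last vertex, or a tail, lies in the main component of $X-B_r(x)$. To \emph{join two arms in $B_r(x)$} is to form a walk from a final segment of each and a walk in $B_r(x)$ between their first vertices.

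\begin{lem}\label{junction}
For all $m,K,C$ there is $r$ such that the following holds for every $r$-deep piece. Split $2m$ pairwise $2K$-far, $r$-long $C$-arms at $x$ into two classes of size $m$. Then, for some perfect matching between the classes, the matched pairs can be joined in $B_r(x)$ by pairwise $K$-far walks.
\end{lem}

\begin{proof}
Let $r_0=C$, $r_{i+1}=D(r_i)+C+3K$, and $r=r_m$. For $i=m-1,\dots,0$, take an unused arm from each class. Their last vertices at distance $r_i+1$ from $x$ are joined by a path in $B_{D(r_i)}(x)\setminus B_{r_i}(x)$. Lemma~\ref{rung}, applied to the unused arms, gives a rung between the classes. Use it to join the two arms at its ends. The resulting walk avoids $B_{r_i-K-C}(x)$, so it is $K$-far from all later rungs.
\end{proof}

We call this construction a \emph{junction} of radius $r$. It gives no control over the matching. A \emph{$K$-switch of radius $C$} at $x$ consists of four pairwise $K$-far $C$-arms such that, for each of the three pairings, the pairs can be joined in $B_C(x)$ by two $K$-far walks.

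The next lemma is the main step. In the absence of a switch, the translates of a geodesic would have an invariant left-to-right order, which an automorphism with finite orbits cannot preserve.

\begin{lem}\label{switch}
For every $K$ there is $C$ such that the following holds for all $R\ge C$. If $Y$ is a non-rigid $R$-deep piece, then some central vertex has a $K$-switch of radius $C$ whose arms are $R$-long.
\end{lem}

\begin{proof}
Let $W$ be given by Lemma~\ref{cable} for four $4K$-far wires. Here `bounded' means bounded in terms of $X$ and $K$. We will choose bounded constants $C_1\ll\theta\ll C$, in this order. Let $s_0=100R$.

Fix a central vertex $o$, and let $h=d(o,\cdot)$. Some $u\in\Gamma_Y$ fixes $B_{3s_0}(o)$ pointwise and moves an end of $Y$. Let $\gamma$ be a geodesic ray from $o$ to that end, and call the rays $u^i\gamma$ \emph{rails}. Since $u$ preserves $h$, its orbits are finite. Since $d(\gamma_s,u\gamma_s)\to\infty$, there is a least $s$ for which the orbit $O=\langle u\rangle\gamma_s$ has diameter at least $101\theta$. Up to height $s$, all rails are at bounded distance from $\gamma$.

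Take a $(4,4K,W)$-cable along $\gamma$. Its translates are cables along the other rails, and corresponding wires coincide up to height $2s_0$. Every junction below is centred at height at least $s_0/4$. Each of its arms leads, outside the relevant ball, to $B_W(o)$ or to an end of $Y$, possibly after continuing along a rail. Thus its arms are long enough for Lemma~\ref{junction}.

Call a walk \emph{$c$-straight} if $d(p,q)\le h(q)-h(p)+c$ whenever $p$ precedes $q$. Rails, wires, and walks of bounded diameter are $c$-straight for bounded $c$. The constants add under concatenation.

\begin{claim}
Given any two or three pairwise $\theta$-far points of $O$, and equally many of the four wires, there are pairwise $2K$-far walks that follow these wires up to height $2s_0$ and end at these points, in some order. They are $c$-straight and within distance $c$ of the rails, where $c$ is bounded and independent of $\theta$.
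\end{claim}

Take rails $\gamma^1,\gamma^2,\gamma^3$ through the points, omitting $\gamma^3$ if there are only two. Let $s_1\le s$ be the greatest height at which two of them, say $\gamma^1$ and $\gamma^2$, are within distance $8K$. Then $3s_0\le s_1\le s-(\theta-8K)/2$, and the rails are pairwise $4K$-far between heights $s_1+1$ and $s$. Use the cable along $\gamma^1$. A junction at $\gamma^1_{s_1}$, of some bounded radius $r_1\ge W+4K$, joins these segments of $\gamma^1$ and $\gamma^2$ to two of the wires, cut off when they first reach height $s_1-4K$. This proves the claim for two points.

For three points, let $s_2\le s_1$ be the greatest height at which $\gamma^1$ and $\gamma^3$ are within distance $10r_1$. Consider a junction at $\gamma^1_{s_2}$ that joins $\gamma^3$ and the two wires, above height $s_2$, to all three wires, below height $s_2-4K$. It has some bounded radius $r_2\ge r_1$. If $s_2<s_1-10r_2$, then use both junctions. In this case, the part of $\gamma^3$ above $s_2$ is $4K$-far from the first junction and from the used parts of the wires. Otherwise, all three rails are within distance $30r_2$ of $\gamma^1_{s_1}$ at height $s_1$, and a single junction joins them to the three wires. Choosing $\theta$ much larger than all these radii proves the claim.

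For $x,y\in O$, write $x\to y$ if there are two $2K$-far, $C_1$-straight walks within distance $C_1$ of the rails, which follow wires $1$ and $2$ up to height $s_0/2$ and end at $x$ and $y$ respectively. This relation is $u$-invariant.

For each pair of wires, fix a junction at $\gamma_{s_0}$ that joins wires $1$ and $2$ below to this pair above. Orient the pair away from the wire that is joined to wire $1$. This tournament on four wires contains a transitive triple. Apply the claim to that triple, and insert the fixed junction for each pair in turn. For a suitable $C_1$, this shows that any three pairwise $\theta$-far points of $O$ can be named so that $x\to y$, $y\to z$ and $x\to z$. Similarly, any two $\theta$-far points are related in at least one direction.

\begin{claim}
There are $x,y,x'\in O$ with $x\to y\to x'$, $d(x,y)>\theta$, and $d(x,x')\le d(x,y)/100$.
\end{claim}

If a $\theta$-far pair is related in both directions, take $x'=x$. Otherwise $\to$ is transitive on pairwise $\theta$-far triples. Choose $v\in\langle u\rangle$ with $d(\gamma_s,v\gamma_s)\ge101\theta$, and let $x_i=v^i\gamma_s$. Replacing $v$ by its inverse if necessary, we have $x_i\to x_{i+1}$ for all $i$. Since $O$ is finite, there is a least $j\ge1$ with $d(x_0,x_{j+1})\le\theta$. By transitivity, $x_0\to x_j$. So $x_0,x_j,x_{j+1}$ prove the claim.

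Take pairs of walks witnessing $x\to y$ and $y\to x'$. Extend the walk ending at $x'$ by a shortest path to $x$. Then extend both pairs from $x$ and $y$ by the same two rays, defined as follows. Follow rails upwards from $x$ and $y$. If these ever come within distance $8K$ at equal heights, then at the first such height use a junction to pass onto two wires of the cable along one of them.

This gives two pairs of rays $\mathcal A$ and $\mathcal A'$, all $c'$-straight for bounded $c'$. Each pair is $2K$-far. Indeed, the old and new parts can only be close at heights within $d(x,y)/50$ of $s$, where each ray is within distance $d(x,y)/10$ of its own point $x$ or $y$. The two pairs have the same beginnings and the same tails, but match them in opposite ways.

Choose $s'$, a bounded amount above $s$, such that both pairs use only their common tails from height $s'-2K$ onwards. For $s_0/4\le j\le s'$, all four rays pass within bounded distance of $\gamma_j$. Take $\mathcal A$ up to its first vertices of height $j-2K$, and $\mathcal A'$ from its last vertices of height $j+2K$. A junction of bounded radius at $\gamma_j$ joins them into two $K$-far rays. For $j=s_0/4$ we may use $\mathcal A'$ itself, and for $j=s'$ we may use $\mathcal A$ itself. So, for some $j$, the choices at $j$ and $j+1$ give different matchings.

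Thus the two lower arms from $\mathcal A$ can be joined to the two upper arms from $\mathcal A'$ in both ways, within a bounded ball around $\gamma_j$. For the third pairing, join the upper arms by a shortest path near $\gamma_j$. Join the lower arms by a shortest path at a height that is lower by a sufficiently large bounded amount. This gives the required switch at the central vertex $\gamma_j$.
\end{proof}

\section{Inaccessible graphs}\label{sec:end}

We need two lemmas for redirecting the arms of a switch.

\begin{lem}\label{match}
Let $Q_1,\dots,Q_q$ be pairwise $2K$-far finite walks, and let $\mathcal B$ be a finite family of pairwise $3K$-far rays. Suppose that each $Q_i$ comes within distance $K$ of at least $q$ of these rays. Then there are $q$ pairwise $K$-far rays, the $i$th consisting of an initial segment of $Q_i$, a path of length at most $K$, and a tail of a member of $\mathcal B$.
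\end{lem}

\begin{proof}
Grow initial segments of the walks, starting from their first vertices. On each ray, \emph{mark} the last vertex within distance $K$ of the current segments, if there is one. A mark is within distance $K$ of exactly one segment, which \emph{holds} it. While some segment holds no mark, extend it by one vertex.

Each mark remains within distance $K$ of the last vertex of its holder, so no segment holds two marks. A segment holding no mark is not all of $Q_i$, since otherwise the other $q-1$ segments would hold at least $q$ marks. Hence the process ends with each segment holding a mark. Join the segment to its mark, and continue along that ray.
\end{proof}

\begin{lem}\label{transfer}
Let $\mathcal A$ consist of four pairwise $4K$-far rays, and $\mathcal B$ of twenty pairwise $6K$-far rays, all converging to the same end. For any finite set $Z$, tails of the rays in $\mathcal A$ can be replaced by rays avoiding $Z$, so that the resulting four rays are pairwise $K$-far and end in tails of members of $\mathcal B$.
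\end{lem}

\begin{proof}
Say that two rays \emph{touch} if they have no $2K$-far tails. Pass to tails avoiding $N_{2K}(Z)$, first in $\mathcal A$ and then in $\mathcal B$. Do so such that non-touching rays are $2K$-far, and $\mathcal B$ is $4K$-far from the omitted parts of $\mathcal A$.

Let $\mathcal I\subseteq\mathcal A$ be maximal such that its members together touch at most $4|\mathcal I|$ rays of $\mathcal B$. Let $\mathcal B'$ consist of the remaining rays of $\mathcal B$, so $|\mathcal B'|\ge4$. By maximality, each ray of $\mathcal A\setminus\mathcal I$ touches more than four rays of $\mathcal B'$. Redirect these rays onto $\mathcal B'$ using Lemma~\ref{match} with $2K$ in place of $K$. We now have four pebbles on the connected graph $G_K(\mathcal I\cup\mathcal B')$. Slide them until they all lie on $\mathcal B'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{inacc}]
Suppose that $X$ is inaccessible and has no $K$-fat model of $K_t$, where $t\ge3$. For each $R$, Lemma~\ref{pieces} gives an inaccessible $R$-deep piece $Y_R$. It is not rigid, by Corollary~\ref{rigid}. For large $R$, Lemma~\ref{switch} gives a $4K$-switch with $R$-long arms at a central vertex $x_R$, whose radius $C$ does not depend on $R$. Let $W$ be given by Lemma~\ref{cable} for twenty $6K$-far wires.

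Call an end $\epsilon$ of $Y_R$ \emph{good} if there is a $K$-switch of radius $R$ at $x_R$ whose arms are tails of wires of a $(20,6K,W)$-cable along a geodesic ray from $x_R$ to $\epsilon$.

\begin{claim}
For some $R$, every end of $Y_R$ is good.
\end{claim}

Otherwise, for each large $R$, choose an end that is not good and a cable along a geodesic ray from $x_R$ to it. Translate and pass to a subsequence so that $x_R=x$, the joining walks of the switch have fixed vertex sets in $B_C(x)$, and all arms and wires converge. The distance from $x$ has uniformly bounded drop along the arms and wires, so we may first shorten them to paths outside $B_{2C}(x)$, and their limits are rays. For each $r$, these rays have tails in one component of $X-B_r(x)$. So they converge to the same end.

Apply Lemma~\ref{transfer} to them with $Z=B_{2C+K}(x)$. This gives a $K$-switch of some finite radius whose arms are tails of the limit wires. For large $R$, the wires of the $R$th cable agree with their limits on a long initial segment, and stay far from $x$ afterwards. So they can replace the limit wires, and the chosen end is good. This proves the claim.

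Fix such an $R$, and write $Y=Y_R$ and $x=x_R$. Let $S$ be a finite set separating two ends of $Y$ in $X$. Choose $c$ such that, for every $y\in V(Y)$, some element of $\Gamma_Y$ maps $S\cup\{x\}$ into $B_c(y)$. Let $K'=R+W+2c+3K$.

Since $Y$ is itself inaccessible, it has arbitrarily thick geodesic rays in its own metric. By Lemma~\ref{cable} applied to $Y$, there is a family $\RR$ of $t(4t+11)$ rays in $Y$ that are pairwise $K'$-far in $X$ and at finite Hausdorff distance from each other. By Corollary~\ref{flat}, $G_K(\RR)$ has a path $\alpha_{-t-5},\dots,\alpha_{t+5}$ whose vertices all have degree $2$. We find crosses avoiding any given finite set, contradicting Lemma~\ref{crossing}(iii).

Take $z$ far out on $\alpha_0$, and a nearest vertex $y$ on $\alpha_5$. Choose $g,g'\in\Gamma_Y$ with $gx\in B_c(z)$ and $g'S\subseteq B_c(y)$. Then $d(gx,g'S)>R$, and $g'S$ separates $gx$ from some end $\epsilon$ of $Y$. Since $g^{-1}\epsilon$ is good, there is a $K$-switch of radius $R$ at $gx$ whose four arms all pass within distance $W$ of $g'S$.

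Cut each arm off at such a point. Extend it by shortest paths to start at $z$ and end at $y$. The resulting walk stays within a distance of $z$ that does not depend on $z$, so Lemma~\ref{trace} applies once $z$ is far enough out. The two extensions meet no set $N_K(\alpha)$ with $\alpha\in\RR\setminus\{\alpha_0,\alpha_5\}$. Therefore the arm meets $N_K(\alpha_{-4}\cup\alpha_4)$. Up to its first vertex in this set, it is $K$-far from $\RR\setminus\{\alpha_{-4},\dots,\alpha_4\}$, and it comes within distance $K$ of at least four of the rays $\alpha_{\pm1},\dots,\alpha_{\pm4}$.

By Lemma~\ref{match}, the arms can be redirected onto four of these eight rays. The new parts are $K$-far from $B_R(gx)$, by the choice of $K'$. Use the switch to join the first of these four rays to the third, and the second to the fourth. This is a cross, and it avoids any given finite set when $z$ is far enough out.
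\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We may assume that $X$ is infinite. Planar graphs have no $K_5$-minor, so (3) implies (2). Clearly (2) implies (1). If (1) holds, then $X$ is accessible by Theorem~\ref{inacc}. Its one-ended pieces are asymptotically minor-excluded, so they are quasi-isometric to planar graphs by Theorem~\ref{oneended}. Now (3) follows from Lemma~\ref{pieces}.
\end{proof}

\end{document}
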